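# The Γ-limit of the Peletier–Röger bilayer energy in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Peletier–Röger model of lipid bilayers is the sum of a perimeter and a Monge–Kantorovich distance. We prove the compactness and lower-bound conjecture of Lussardi, Peletier and Röger for this model, in every dimension and without regularity assumptions. In $\mathbb R^3$ we determine the full Γ-limit. It is the Canham–Helfrich energy $\int(\frac14H^2-\frac16K)$, and its domain consists of the doubled surfaces that are locally finite ordered stacks of sheets with square-integrable curvature. As a consequence, minimizers converge to a round spherical bilayer.

## 1. Introduction and results

Fix $d\ge2$ and $M>0$. Let $\mathcal K_\varepsilon$ be the set of pairs $u\in BV(\mathbb R^d;\{0,\varepsilon^{-1}\})$, $v\in L^1(\mathbb R^d;\{0,\varepsilon^{-1}\})$ with $uv=0$ and $\int u=\int v=M$. They describe lipid tails and heads. With $d_1$ the Monge–Kantorovich distance, set
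$$\mathcal F_\varepsilon(u,v)=\varepsilon\int|\nabla u|+\frac1\varepsilon d_1(u,v),\qquad \mathcal G_\varepsilon=\frac{\mathcal F_\varepsilon-2M}{\varepsilon^2}.$$
The model prescribes no surface. The basic question is whether it produces closed bilayers governed by a bending energy as $\varepsilon\to0$.

### Previous results

- Peletier and Röger [PR] introduced the model. For $d=2$ they proved Γ-convergence to an elastica functional on systems of closed curves without transversal crossings.
- For $d=3$, Lussardi, Peletier and Röger [LPR] proved a lower estimate at fixed $\varepsilon$ and constructed recovery sequences for smooth surfaces. Compactness and the liminf inequality are their Conjecture 2.4.
- Lussardi and Röger [LR] proved compactness and a liminf inequality for a simplified surface–director energy. There the layer has constant mass per unit area, and the director is a Lipschitz unit field on the whole surface. Neither property holds for general configurations of the original model. See [FR] for a recent account.
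- Minimizers exist for each $\varepsilon$ [CG, NTV]. They are balls when the perimeter dominates [CG], which is the regime opposite to ours.

To my knowledge, the conjecture and the identification of the Γ-limit have remained open.

### Generalized surfaces

Write $\mathcal H=\mathcal H^{d-1}$ and $P_y=I-y\otimes y$. The symbol $\rightharpoonup$ denotes convergence of measures against $C_c$.

An *oriented varifold* in an open set $\Omega$ is a Radon measure $V$ on $\Omega\times\mathbb S^{d-1}$. Its projection to $\Omega$ is the weight $\|V\|$. It is *integral* if $V=(\beta_+\delta_n+\beta_-\delta_{-n})\mathcal H\llcorner\Sigma$, where $\Sigma$ is rectifiable with unit normal $n$ and $\beta_\pm$ take values in $\mathbb N_0$. It is *symmetric* if it is invariant under $y\mapsto-y$. An oriented hypersurface $S$ defines a varifold $V_S$. A set $E$ of finite perimeter defines $V_E$ through its outer normal $\nu_E$.

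Following [Hu, DS], a matrix field $A\in L^2(V)$ with $Ay=0$ is a *shape operator* of $V$ if
$$\int y\wedge\nabla^V\psi\,dV=0\quad\text{for all }\psi\in C^1_c(\Omega\times\mathbb R^d),\qquad \nabla^V\psi:=P_y\nabla_x\psi+A^T\nabla_y\psi.\tag{1.1}$$
For a smooth hypersurface without boundary, this is Stokes' theorem with $A=D_S\nu$. Put
$$H=\operatorname{tr}A,\qquad Q(A)=\tfrac16H^2+\tfrac1{12}|A|^2 .$$
For $d=3$ and symmetric $A$ we have $Q=\frac14H^2-\frac16K$, where $K=\det A|_{y^\perp}$. If $\mu$ is the weight of a symmetric integral varifold $V$ with shape operator $A$, set
$$\mathcal W(\mu)=\int Q(A)\,dV .$$
Such a $\mu$ is a Hutchinson curvature varifold without boundary and with even multiplicity (see Section 2).

**Theorem 1 (the conjecture, in all dimensions).** *Let $\varepsilon_k\to0$ and $(u_k,v_k)\in\mathcal K_{\varepsilon_k}$ with $\sup_k\mathcal G_{\varepsilon_k}(u_k,v_k)<\infty$. Along a subsequence, $u_k\,dx\rightharpoonup\mu$, where $\mu$ is the weight of a symmetric integral varifold with a symmetric shape operator, and*
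$$\mathcal W(\mu)\le\liminf_k\mathcal G_{\varepsilon_k}(u_k,v_k).$$
*If $\mu=2\mathcal H\llcorner\Sigma$ has mass $M$ and $\Sigma$ is a smooth closed embedded hypersurface, equality is attained by some sequence.*

Closed surfaces are compact and without boundary, but need not be connected.

Not every curvature varifold of even multiplicity arises as a limit. For $d=3$ we determine those that do.

**Definition.** A set $E$ of finite perimeter in $\Omega\subset\mathbb R^3$ *bounds a sheet* if $V_E$ has a shape operator in $\Omega$ and $|D1_E|$ has density one at every point of its (possibly empty) support in $\Omega$.

A finite, compactly supported measure $\sigma$ on $\mathbb R^3$ is *layered* if every point has a neighbourhood $\Omega$ on which $\sigma=|Df|$ for a bounded $f\in BV(\Omega;\mathbb Z)$ whose superlevel sets $\{f\ge j\}$ all bound sheets. We call $f$ a *height function*.

Thus a layered surface is locally a finite stack of sheets. They may touch or coincide, but they do not cross.

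**Theorem 2 (the full Γ-limit).** *Let $d=3$. With respect to the convergence $u\,dx\rightharpoonup\mu$, the functionals $\mathcal G_\varepsilon$ Γ-converge to*
$$\mathcal G_0(\mu)=\begin{cases}\mathcal W(\mu)&\text{if }\mu/2\text{ is layered and }\mu(\mathbb R^3)=M,\\ \mathcal W(\mu)+\frac{20\pi}3&\text{if }\mu/2\text{ is layered and }\mu(\mathbb R^3)<M,\\ +\infty&\text{otherwise.}\end{cases}$$

The second line is the exact cost of losing mass at infinity.

**Theorem 3 (ground states).** *Let $d=3$. Then $\inf_{\mathcal K_\varepsilon}\mathcal G_\varepsilon\to20\pi/3$. If $\mathcal G_\varepsilon(u_\varepsilon,v_\varepsilon)\to20\pi/3$, then, after translations, $u_\varepsilon\,dx\rightharpoonup2\mathcal H^2\llcorner\partial B_R$ with $8\pi R^2=M$.*

By scaling, the minimum of $\operatorname{Per}(E)+d_1(1_E,1_F)$ over disjoint sets $E,F\subset\mathbb R^3$ of volume $m$ is therefore $2m+\frac{20\pi}3+o(1)$ as $m\to\infty$.

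We also obtain a relaxation theorem for embedded surfaces. For related results on curves see [BM, PR].

**Theorem 4.** *For a finite measure $\sigma$ on $\mathbb R^3$ the following are equivalent.*

1. *$\sigma$ is layered.*
2. *$\mathcal H^2\llcorner\Sigma_i\rightharpoonup\sigma$ for some smooth closed embedded surfaces $\Sigma_i$ with bounded area and bounded $\int|A|^2$.*
3. *There are such $\Sigma_i$ with, in addition, $\mathcal H^2(\Sigma_i)\to\sigma(\mathbb R^3)$ and $2\int_{\Sigma_i}Q(A)\to\mathcal W(2\sigma)$.*

### Outline

The direction of optimal transport is uncontrolled where the layer is thin. That set has area $O(\varepsilon^2)$, and elsewhere the direction is $O(1/\varepsilon)$-Lipschitz. A Lipschitz extension therefore has bounded Dirichlet energy on the interface. This leads to Theorem 1 (Sections 3 and 4).

In $\mathbb R^3$ we cut the interfaces along short curves and reassemble them into nested boundaries, which shows that limits are layered (Section 6). An order-preserving smoothing then provides recovery sequences (Section 7).

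## 2. Preliminaries

Testing (1.1) with $(|y|^2-1)\psi$ gives $y\wedge A^Ty=0$. Since $y\cdot A^Ty=0$, we get $A^Ty=0$. Testing the $(i,j)$ component with $y_j\psi$ and summing over $j$ gives
$$\int\nabla^V\psi\,dV=\int Hy\,\psi\,dV.\tag{2.1}$$
In particular the first variation is given by the mean curvature vector $-Hy$.

If $V$ is integral, $A$ is unique. Indeed, one can test with $\zeta(x)\chi(y)$ and prescribe $\nabla\chi$ independently at $n(x)$ and $-n(x)$. If $V$ is also symmetric, uniqueness gives $A(x,-y)=-A(x,y)$. Then (2.1) with $\psi=\Phi(x,P_y)$ is Hutchinson's identity, with curvature tensor $-(A_{ji}y_k+A_{ki}y_j)$.

We use the standard theory of $BV$ functions [AFP], the Federer–Fleming compactness theorem [S1], and Allard's integral compactness theorem and isoperimetric inequality [Al].

We also use Simon's monotonicity formula ([S2], [KS, Appendix A]). Let $\sigma$ be the weight of an integral 2-varifold in $\Omega\subset\mathbb R^3$ with mean curvature $\vec H\in L^2$. Its density $\Theta$ exists everywhere and is at least $1$ on the support. For $s<r$, $B_r(x)\subset\Omega$ and $\eta>0$,
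$$s^{-2}\sigma(B_s(x))\le(1+\eta)r^{-2}\sigma(B_r(x))+C_\eta\int_{B_r(x)}|\vec H|^2d\sigma.\tag{2.2}$$
Hence $cr^2\le\sigma(B_r(x))\le Cr^2$ for small $r$, locally uniformly for $x\in\operatorname{spt}\sigma$. We call these the *density bounds*. If $\Omega=\mathbb R^3$ and $\sigma$ is finite, they are uniform, the support is compact, and
$$\pi\Theta(x_0)+\int\Big|\frac{\vec H}4+\frac{(x-x_0)^\perp}{|x-x_0|^2}\Big|^2d\sigma(x)=\frac1{16}\int|\vec H|^2d\sigma.\tag{2.3}$$

## 3. Transport rays

The method of rays and mass coordinates comes from [PR, LPR], and the Lipschitz property of ray directions from [CFM]. We give a short proof of the basic estimate in all dimensions, together with the lower bound on ray lengths that we need.

**Lemma 3.1.** *Let $L$ be symmetric with eigenvalues $\lambda_1,\dots,\lambda_{d-1},0$. Let $I\ni0$ be an open interval on which all $1+t\lambda_i>0$. Put $J(t)=\prod_i(1+t\lambda_i)$, and let $T$ be the inverse of $t\mapsto\int_0^tJ$ on $I$. Then $T'''(0)=12Q(L)$. If $T$ is defined on $(-h,h)$, then*
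$$\int_0^h\big(T(s)-T(-s)\big)ds\ge h^2+h^4Q(L),\qquad I\supset(-2^{1-d}h,\,2^{1-d}h).$$

*Proof.* Let $p_k(t)=\sum_i(\lambda_i/(1+t\lambda_i))^k$. Then $J'=p_1J$, $p_k'=-kp_{k+1}$ and $\frac d{ds}=J^{-1}\frac d{dt}$. Hence
$$T'''=\frac{p_2+2p_1^2}{J^3},\qquad T^{(5)}=\frac{6p_4+22p_1p_3+46p_1^2p_2+7p_2^2+24p_1^4}{J^5}.$$
Since $p_3^2\le p_2p_4$ and $22^2\le4\cdot6\cdot46$, we have $T^{(5)}\ge0$. Taylor's formula gives $T(s)-T(-s)\ge2s+4Q(L)s^3$, which we integrate.

For the last claim we may assume $\sum\lambda_i\le0$, by reflection. Then $J(t)\le e^{t\sum\lambda_i}\le1$ for $t>0$, so $I\supset[0,h)$. It follows that $\lambda_i\ge-1/h$, and so $J\le2^{d-1}$ on $I\cap[-h,0]$. Therefore $I\supset(-2^{1-d}h,0]$. ∎

**Proposition 3.2.** *Let $U$ be a bounded smooth open set, with boundary $S$ and outer normal $\nu$. Let $0\le g\le1$ have compact support, vanish on $U$, and satisfy $\int g=|U|$. Put*
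$$G=\varepsilon^{-2}\Big(\mathcal H(S)+\varepsilon^{-2}d_1(1_U,g)-2\varepsilon^{-1}|U|\Big).$$
*There is a function $m\ge0$ on $S$, and on $\{m>0\}$ there are a unit field $\theta$ with $c:=\theta\cdot\nu>0$ and a symmetric matrix field $L$ with $L\theta=0$, such that:*

1. *the approximate tangential derivative of $\theta$ is $D_S\theta=LP_\nu$;*
2. *outside a null set, $\theta$ is $(C_d/\varepsilon)$-Lipschitz on $\{m\ge\frac12\}$ for the Euclidean distance;*
3. *$\big|\int_U\zeta\,dx-\varepsilon\int_S\zeta m\,d\mathcal H\big|\le\operatorname{Lip}(\zeta)\,d_1(1_U,g)$ for all Lipschitz $\zeta$;*
4. *the following estimate holds:*
$$G\ge\int_S\frac{(m-1)^2}{\varepsilon^2}\,d\mathcal H+\int_{\{m>0\}}\Big[\frac{m^2}{\varepsilon^2}\Big(\frac1c-1\Big)+\frac{m^4}{c^3}Q(L)\Big]d\mathcal H .$$

*Proof.* Let $\gamma$ be an optimal plan from $1_U$ to $g$. Let $\phi$ be a 1-Lipschitz Kantorovich potential, so that $\phi(x')-\phi(x)=|x'-x|$ for $\gamma$-a.e. $(x,x')$.

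*Step 1: the direction field.* Let $R_\delta$ be the closed set of points $p$ such that $\phi(p+\delta e)-\phi(p-\delta e)=2\delta$ for some unit vector $e$. Comparing $\phi(z)$ with $\phi(p\pm\delta e)$ gives
$$|\phi(z)-\phi(p)-e\cdot(z-p)|\le|z-p|^2/(2\delta)\qquad\text{for all }z.\tag{3.1}$$
Thus $e=\nabla\phi(p)=:\theta(p)$. For $p,q\in R_\delta$ and $|z-p|=|p-q|$, apply (3.1) to the pairs $(p,z)$, $(q,z)$ and $(q,p)$. This shows that $\theta$ is $(3/\delta)$-Lipschitz on $R_\delta$. By Whitney's extension theorem [St, Ch. VI], there is $\Phi\in C^{1,1}$ with $\Phi=\phi$ and $\nabla\Phi=\theta$ on $S\cap R_\delta$.

Put $\Psi(p,t)=p+t\theta(p)$. Let $I_p\ni0$ be the maximal open interval on which $\phi(\Psi(p,t))=\phi(p)+t$.

*Step 2: the Jacobian of $\Psi$.* Almost every $p\in S\cap R_\delta$ is a density point of this set at which $\nabla\Phi|_S$ is differentiable. At such $p$, the form $\tau'\cdot D_S\theta\,\tau$ on $T_pS$ is symmetric, and $D_S\theta$ takes values in $\theta^\perp$.

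Suppose first that $\theta(p)\in T_pS$. Choose $q_t=p+t\theta(p)+o(t)$ in $S\cap R_\delta$. For small $t$, the point $p+t\theta(p)$ lies in $R_{\delta/2}$ and has direction $\theta(p)$. So $\theta(q_t)-\theta(p)=o(t)$. Hence $(D_S\theta)\theta=0$, and the Jacobian $J\Psi(p,\cdot)$ vanishes.

Otherwise, extend $D_S\theta$ from $T_pS$ to a symmetric matrix $L$ with $L\theta=0$. Then
$$J\Psi(p,t)=|\theta\cdot\nu|\prod_i|1+t\lambda_i|.$$
For $t\in I_p\setminus\{0\}$, the function $(\operatorname{sign}t)\Phi+|\cdot-\Psi(p,t)|$ has zero gradient at $p$ and attains its minimum over $S\cap R_\delta$ there. Its Hessian along $S$ is therefore nonnegative, which says $1+t\lambda_i\ge0$. Since $I_p$ is open, these inequalities are strict.

*Step 3: the mass.* For $\gamma$-a.e. $(x,x')$ we have $x\in U$ and $x'\notin\overline U$. Let $p$ be the first point of $S$ on the segment from $x$ to $x'$. Then $p\in\bigcup_\delta R_\delta$ and $\theta(p)\cdot\nu(p)\ge0$. Moreover $x=\Psi(p,t_-)$ and $x'=\Psi(p,t_+)$, with $t_-<0<t_+$ in $\overline{I_p}$.

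Let $\gamma_\pm$ be the image of $\gamma$ under $(x,x')\mapsto(p,t_\pm)$. Both marginals of $\gamma$ are at most Lebesgue measure. So for compact $Z\subset(S\cap R_\delta)\times\mathbb R$ the area formula gives
$$\gamma_\pm(Z)\le|\Psi(Z)|\le\int_ZJ\Psi .$$
Thus $\gamma_\pm$ have densities $g_\pm\le J\Psi$. Define $m$ by writing their common marginal on $S$ as $\varepsilon m\mathcal H$. By Step 2, $c>0$ and (1) hold a.e. on $\{m>0\}$. Assertion (3) follows from $|x-p|\le|x-x'|$.

For a.e. $p$ with $m(p)>0$, the functions $g_\pm(p,\cdot)\le cJ$ live on the two halves of $I_p$, and each has integral $\varepsilon m$. So Lemma 3.1 applies with $h=\varepsilon m/c$. If $m\ge\frac12$, it gives $p\in R_{2^{-d}\varepsilon}$, which proves (2).

The moment $\int|t|g_\pm\,dt$ is smallest when the mass lies as close to $0$ as the bound $cJ$ allows. Therefore
$$d_1(1_U,g)=\iint|t|(g_++g_-)\,dt\,d\mathcal H\ge\int_{\{m>0\}}c\int_0^h\big(T(s)-T(-s)\big)ds\,d\mathcal H\ge\int_{\{m>0\}}\Big(\frac{\varepsilon^2m^2}c+\frac{\varepsilon^4m^4}{c^3}Q(L)\Big)d\mathcal H.$$
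Since $|U|=\varepsilon\int_Sm$, this is (4). ∎

## 4. Proof of Theorem 1

Pass to a subsequence along which the energies converge to their lower limit.

### 4.1. Reduction to smooth sets

Fix $(u,v)\in\mathcal K_\varepsilon$ of finite energy. Let $U=\{u>0\}$, and let $\gamma$ be an optimal plan from $1_U$ to $\varepsilon v$. Intersecting $U$ with a large ball $B_R$ and restricting $\gamma$ increases neither perimeter nor cost, and changes the volume arbitrarily little. So assume $U\subset B_R$, with the second marginal of $\gamma$ at most $1_{U^c}$.

Choose smooth open sets $U_i\subset B_{R+1}$ converging to $U$ in $L^1$ and in perimeter. Restrict $\gamma$ to $U_i\times(B_i\setminus U_i)$. The mass of $U_i$ left untransported tends to zero. A fixed annulus outside $B_{R+1}$ of volume $|U|+1$ has unused capacity at least $1$, so this mass can be sent there at cost $o(1)$.

Hence there are pairs $(U_k,g_k)$ as in Proposition 3.2 with
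$$\|\varepsilon_k^{-1}1_{U_k}-u_k\|_{L^1}\to0,\qquad G_k\le\mathcal G_{\varepsilon_k}(u_k,v_k)+o(1).$$
Put $S_k=\partial U_k$ and $\mu_k=\mathcal H\llcorner S_k$. The energy bound gives $\mu_k(\mathbb R^d)\le C$ and $d_1(1_{U_k},g_k)\le C\varepsilon_k^2$. By parts (3) and (4) of the proposition,
$$\mu_k(\mathbb R^d)\to M,\qquad\mu_k-u_k\,dx\rightharpoonup0.\tag{4.1}$$

### 4.2. Extension of the director

We omit the index $k$ for a moment. By Kirszbraun's theorem, extend $\theta|_{\{m\ge1/2\}}$ to a $(C/\varepsilon)$-Lipschitz map $\tilde\theta$ from $\mathbb R^d$ to the closed unit ball. Put $\hat A=m^2L\,1_{\{m\ge1/2\}}$. Then $\int_SQ(\hat A)\le G$.

The set $\{m<\frac12\}$ has area at most $4G\varepsilon^2$. So on this set
$$\int|D_S\tilde\theta|^2\le C,\qquad\int|D_S\tilde\theta|\le C\varepsilon,\qquad\int|\tilde\theta-\nu|^2\le C\varepsilon^2 .$$
On $\{m\ge\frac12\}$ we use $L\nu=L(\nu-\theta)$ and obtain
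$$|\theta-\nu|^2\le8m^2(c^{-1}-1),\qquad|D_S\tilde\theta|\le4|\hat A|,\qquad|D_S\tilde\theta-\hat A|\le C\big(|m-1|+|\theta-\nu|\big)|\hat A| .$$
Approximate $\tilde\theta$ in $W^{1,2}(S)$ by smooth maps into the closed unit ball. We obtain smooth $\theta_k:\mathbb R^d\to\overline B_1$ and a constant $\Lambda$ with
$$\int|\theta_k-\nu_k|^2d\mu_k\to0,\qquad\int|D_S\theta_k|^2d\mu_k\le\Lambda,\tag{4.2}$$
$$\int|D_S\theta_k-\hat A_k|\,d\mu_k\to0,\qquad\int Q(\hat A_k)\,d\mu_k\le G_k.\tag{4.3}$$

### 4.3. Curvature of the limit

**Lemma 4.1.** *Assume (4.2). Let $W_k$ be restrictions of $V_{S_k}$ to Borel sets, with $W_k\rightharpoonup W$ in $\Omega$. Along a subsequence, $(D_S\theta_k)W_k\rightharpoonup AW$, where $Ay=0$ and $\int|A|^2dW\le\liminf\int|D_S\theta_k|^2dW_k$. For $\psi\in C^1_c(\Omega\times\mathbb R^d)$,*
$$\int\nu_k\wedge\nabla_S[\psi(x,\theta_k(x))]\,dW_k\to\int y\wedge(P_y\nabla_x\psi+A^T\nabla_y\psi)\,dW.$$

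*Proof.* The first part is weak compactness and lower semicontinuity for measure-function pairs [Hu, §4]. For the second part, apply the chain rule and replace $\nabla\psi(x,\theta_k)$ by $\nabla\psi(x,\nu_k)$. The error tends to zero by (4.2), uniform continuity and the Cauchy–Schwarz inequality. ∎

Along a subsequence $V_{S_k}\rightharpoonup V$, and by (4.1) $u_k\,dx\rightharpoonup\mu:=\|V\|$. Stokes' theorem gives $\int_{S_k}\nu_k\wedge\nabla_SF=0$ for all $F\in C^1$. So Lemma 4.1 shows that $V$ has a shape operator $A$. By (4.3) we also have $\hat A_kV_{S_k}\rightharpoonup AV$. Hence $A$ is symmetric, and by convexity of $Q$,
$$\int_{\Omega\times\mathbb S^{d-1}}Q(A)\,dV\le\liminf_k\int_\Omega Q(\hat A_k)\,d\mu_k\qquad\text{for every open }\Omega.\tag{4.4}$$

### 4.4. Integrality and even multiplicity

Fix a unit vector $e$. By the coarea formula and Fatou's lemma, for a.e. $t\in(0,1)$ the integral currents carried by $S_k\cap\{\theta_k\cdot e>t\}$ have bounded boundary mass along a subsequence.

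Let $O$ be the cap $\{y\cdot e>t\}$. Except for countably many $t$, these currents converge to the current with normal vector measure $\int_Oy\,dV(\cdot,y)$. By the Federer–Fleming theorem, that current is integer rectifiable. Choose countably many such caps forming a base for the topology of the sphere.

We have $tV(\cdot\times O)\le e\cdot\int_Oy\,dV$, and finitely many of the caps cover the sphere. So $\|V\|\ll\mathcal H\llcorner\Sigma$ for a rectifiable set $\Sigma$, with normal $n$. Write $V=V_x\,\mathcal H\llcorner\Sigma$, with measures $V_x$ on the sphere. For a.e. $x$ and all the chosen caps,
$$\int_Oy\,dV_x\in\mathbb Z\,n(x).$$
Shrinking $O$ to a point of $\operatorname{spt}V_x$ shows that this point is $\pm n(x)$. It follows that $V_x=\beta_+\delta_n+\beta_-\delta_{-n}$ with integers $\beta_\pm$.

Finally, $\nu_k\mu_k=-D1_{U_k}\rightharpoonup0$, because $|U_k|\to0$. Hence $\beta_+=\beta_-$. Together with (4.3) and (4.4), this proves compactness and the lower bound.

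### 4.5. Smooth limits

For $d=3$ the remaining assertion is [LPR, Theorem 2.5]. Here is a proof in all dimensions. For $p\in\Sigma$, let $J_p,T_p$ be as in Lemma 3.1 with $L=A(p)$. In the coordinates $(p,s)\mapsto p+T_p(s)\nu(p)$ the volume element is $d\mathcal H\,ds$. Put $m_\pm=1\pm\varepsilon H$ and
$$\{u>0\}=\{|s|<\varepsilon\},\qquad\{v>0\}=\bigcup_\pm\{\varepsilon<\pm s<\varepsilon+\varepsilon m_\pm\}.$$
Then $(u,v)\in\mathcal K_\varepsilon$ for small $\varepsilon$, and $u\,dx\rightharpoonup2\mathcal H\llcorner\Sigma$.

We have $T_p(\pm\varepsilon)=\pm\varepsilon+O(\varepsilon^2)$ in $C^1(\Sigma)$. So the two interfaces have area elements $J_\pm+O(\varepsilon^4)$, where $J_\pm=J_p(T_p(\pm\varepsilon))=m_\pm+O(\varepsilon^2)$.

Transport the mass by reflecting $s$ about $\pm\varepsilon$. The contribution to $d_1(\varepsilon u,\varepsilon v)$ per unit area of $\Sigma$ is
$$\sum_\pm\int_0^{\varepsilon m_\pm}\big(T_p(\pm\varepsilon+s)-T_p(\pm\varepsilon-s)\big)ds=\sum_\pm\Big(\frac{\varepsilon^2m_\pm^2}{J_\pm}+\varepsilon^4Q(A)\Big)+O(\varepsilon^5).$$
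Since $J+m^2/J=2m+(m-J)^2/J$ and $m_++m_-=2$, we get $\mathcal G_\varepsilon(u,v)\le2\int_\Sigma Q(A)+O(\varepsilon)$. ∎

## 5. A Poincaré inequality, and properties of sheets

From now on $d=3$. The next lemma is a version of Menne's Sobolev–Poincaré inequality [Me]. We include the proof.

**Lemma 5.1.** *There are $\kappa,C>0$ with the following property. Let $V$ be integral in $B_{20r}$, with shape operator satisfying $\|A\|_{L^2}\le\kappa$. If $F\in C^1(\mathbb R^3\times\mathbb R^3)$ and $V(\{F>0\})\le\frac23\pi(20r)^2$, then*
$$\Big(\int_{B_r}F_+^2\,dV\Big)^{1/2}\le C\int_{B_{20r}}|\nabla^VF|\,dV.$$

*Proof.* Scale to $r=1$. For $t>0$ let $V_t=V\llcorner\{F>t\}$, which is integral. Put
$$a(s)=\|V_t\|(B_s),\qquad b(t)=-\frac d{dt}\int_{\{F>t\}}|\nabla^VF|\,dV.$$
Apply (2.1) to $\zeta(x)\chi(F)$ and let $\chi\to1_{(t,\infty)}$. For a.e. $t$, the first variation of $V_t$ is bounded by the projection of $|H|V_t$ plus a measure of mass $b(t)$. By Minkowski's inequality it suffices to prove $a(1)^{1/2}\le Cb(t)$.

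This is trivial if $b(t)\ge\kappa$. Otherwise the total first variation of $V_t$ is at most $C\kappa$. Given $c_0>0$, we then have $a(2)\le c_0$ provided $\kappa$ is small. If not, Allard's compactness theorem would give a stationary integral varifold in $B_{20}$, of mass at most $\frac23\pi20^2<\pi18^2$, whose support meets $\overline B_2$. This contradicts monotonicity.

The isoperimetric inequality gives $a^{1/2}\le C(a'+b(t)+\kappa a^{1/2})$ for a.e. $s\in(1,2)$. For small $\kappa$ this becomes $a^{1/2}\le C_1(a'+b(t))$. If $a(1)^{1/2}>2C_1b(t)$, then $(a^{1/2})'\ge1/(4C_1)$ a.e. on $(1,2)$. This is impossible if we take $c_0<(4C_1)^{-2}$. ∎

We will use the following observation twice.

**(HS)** Suppose that sets $E_k$ have bounded perimeter in a ball, and that $\int|\nu_{E_k}-e|\,d|D1_{E_k}|\to0$ there, with $|e|=1$. Then a subsequence converges to a set $E$ with $-D1_E=e|D1_E|$, and $|D1_{E_k}|\rightharpoonup-e\cdot D1_E=|D1_E|$. So $E$ is the intersection of the ball with a half-space.

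**Lemma 5.2.** *Let $E$ bound a sheet $\Gamma=\Omega\cap\operatorname{spt}|D1_E|$, with normal $\nu$ and shape operator $A$. Let $\Gamma_0\subset\Gamma$ be compact.*

1. *For $x\in\Gamma_0$, uniformly small $r$, and $F\in C^1(\mathbb R^3\times\mathbb R^3)$,*
$$\inf_{a\in\mathbb R}\int_{B_r(x)}|F-a|\,dV_E\le Cr\int_{B_{20r}(x)}|\nabla^{V_E}F|\,dV_E.$$
2. *Let $x_k\in\Gamma_0$ and $r_k\to0$. Along a subsequence, $(E-x_k)/r_k$ converges locally to a half-space with $0$ on its boundary. The boundaries converge as oriented varifolds and locally in Hausdorff distance.*
3. *For a.e. $x\in\Gamma$,*
$$\int_{\Gamma\cap B_r(x)}|\nu(z)-\nu(x)-A(x)(z-x)|\,d\mathcal H^2(z)=o(r^3).$$

*Proof.* By density one, (2.2) and compactness of $\Gamma_0$, we have $\mathcal H^2(\Gamma\cap B_r(x))\le\frac43\pi r^2$ for $x\in\Gamma_0$ and uniformly small $r$. Apply Lemma 5.1 to $\pm(F-a)$, where $a$ is a median of $F$ on $B_{20r}(x)$. This gives (1).

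Taking $F=y_i$ shows that the mean oscillation of $\nu$ on $B_r(x)$ is at most $C\|A\|_{L^2(B_{20r}(x))}$, which tends to zero uniformly. Now (HS) and the lower density bound give (2).

For (3), let $x$ be a Lebesgue point of $A$ and $\nu$. Apply (1) to the components of $F(z,y)=y-A(x)(z-x)$. The derivative of $F$ is $A(z)-A(x)P_{\nu(z)}$, whose norm has mean $o(1)$ on $B_{20r}(x)$. So $F$ has mean oscillation $o(r)$ on $B_r(x)$. Summing over dyadic radii shows that its mean is $\nu(x)+o(r)$. ∎

## 6. Limits are layered

Let $\mathcal A_\Lambda$ be the class of all limits $V_{S_k}\rightharpoonup V$, where the $S_k\subset\mathbb R^3$ are smooth closed oriented embedded surfaces admitting smooth maps $\theta_k:\mathbb R^3\to\overline B_1$ that satisfy (4.2). This class is invariant under translations and dilations. By a diagonal argument it is closed under $\rightharpoonup$. By Lemma 4.1 its members have shape operators.

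**Proposition 6.1.** *If $V\in\mathcal A_\Lambda$ is finite, symmetric and integral, then $\sigma=\|V\|/2$ is layered.*

### 6.1. Cutting and reassembling

**Lemma 6.2.** *Let $V=(\delta_n+\delta_{-n})\sigma\in\mathcal A_\Lambda$, with $n$ a Borel unit field. Let $B$ be an open ball, and $B'$ the closed concentric ball of twice the radius. Suppose there are uniformly bounded smooth vector fields $N_i$ near $B'$ such that*
$$a_i:=\sigma\big(B'\cap\{n\cdot N_i\le\tfrac12\}\big)+\int_{B'\cap\{|n\cdot N_i|\le1/2\}}|\nabla N_i|\,d\sigma\to0 .$$
*Then $n\sigma=-Df$ in $B$ for some $f\in BV(B;\mathbb Z)$. For $E_j=\{f\ge j\}$, each $V_{E_j}$ has a shape operator $A_j$ in $B$, and $\sum_j\int|A_j|^2dV_{E_j}\le\Lambda$.*

*Proof.* *Step 1: cutting.* The images of $\mu_k=\mathcal H^2\llcorner S_k$ under $x\mapsto(x,\theta_k(x))$ converge to $V$. Fix $i$ and put $F_k=\theta_k\cdot N_i$. Upper semicontinuity on compact sets and the Cauchy–Schwarz inequality give
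$$\limsup_k\int_{B'\cap\{|F_k|\le1/2\}}(1+|\nabla_SF_k|)\,d\mu_k\le C\big(a_i+\sqrt{\Lambda a_i}\big).$$
By the coarea formula there is a regular value $t_k\in(0,\frac12)$ of $F_k|_{S_k}$ whose level curve in $B'$ has length at most twice the integral on the left. Let $O_k=S_k\cap\operatorname{int}B'\cap\{F_k>t_k\}$.

Let $\chi:\mathbb R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\frac12,\infty)$. Inside $B'$, the varifolds $V_{O_k}$ and $\chi(F_k)V_{S_k}$ differ only on $\{|F_k|\le\frac12\}$. The latter converge to $\chi(y\cdot N_i)V$, which tends to $\delta_n\sigma$ as $i\to\infty$. Along a diagonal sequence we thus have $V_{O_k}\rightharpoonup\delta_n\sigma$ in $\operatorname{int}B'$, and the boundary of $O_k$ there has length $\ell_k\to0$.

*Step 2: reassembling.* For large $k$, the boundary components of $O_k$ that meet $\overline B$ are finitely many closed curves. Fill each with the cone over one of its points, and let $Z_k$ be the union of these cones. Their total area is at most $\ell_k^2$. For every unit vector $e$, the projection $I_k=\{x\cdot e:x\in Z_k\}$ is compact and has length at most $\ell_k$.

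The result is an integral cycle in $B$. It is therefore the boundary of some $f_k\in BV(B;\mathbb Z)$ [S1, §27]. Off $Z_k$ we have $-Df_k=\nu_k\mathcal H^2\llcorner O_k$, and $|Df_k|(Z_k)\to0$. After subtracting integers and passing to a subsequence, $f_k\to f$ in $L^1(B)$, with
$$-Df=n\sigma,\qquad|Df_k|\rightharpoonup\sigma=|Df|.$$

Let $E_{k,j}=\{f_k\ge j\}$. The coarea formula gives $|Df_k|=\sum_j|D1_{E_{k,j}}|$. The sum converges and each term is lower semicontinuous, so each term converges. By Reshetnyak's continuity theorem,
$$W_{k,j}:=V_{E_{k,j}}\llcorner(B\setminus Z_k)\rightharpoonup V_{E_j}.$$
The $W_{k,j}$ are restrictions of $V_{S_k}$ to essentially disjoint sets. Lemma 4.1 provides matrix fields $A_j$ with $\sum_j\int|A_j|^2dV_{E_j}\le\Lambda$. It remains to prove (1.1) for them.

*Step 3: the slabs containing the cones are negligible.* Fix a unit vector $e$. We claim that
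$$\int_{B\cap\{x\cdot e\in I_k\}}|e\times\nu_k|^2d\mu_k\to0.\tag{6.1}$$
Choose smooth $h_k:\mathbb R\to\mathbb R$ with $1_{I_k}\le h_k'\le1$ and $\|h_k\|_\infty\to0$. Choose a cutoff $0\le\zeta\le1$ that equals $1$ on $B$. Apply $\int_{S_k}\nu_k\cdot\operatorname{curl}X=0$ to $X=\zeta\,h_k(x\cdot e)\,e\times\theta_k$. Since $\nu_k\cdot\operatorname{curl}$ involves only tangential derivatives,
$$\Big|\int\zeta h_k'\,(e\times\nu_k)\cdot(e\times\theta_k)\,d\mu_k\Big|\le C\|h_k\|_\infty\int\big(|\nabla\zeta|+\zeta|D_S\theta_k|\big)d\mu_k\to0 .$$
By (4.2) we may replace $\theta_k$ by $\nu_k$ on the left. This proves (6.1).

*Step 4: the identity for each level set.* Let $\psi\in C_c^\infty(B\times\mathbb R^3)$ and $\psi_k(x)=\psi(x,\theta_k(x))$. For smooth $g$, the field $g(x\cdot e)\,\nabla\psi_k\times e$ is divergence free. Hence
$$\int g(x\cdot e)\,(e\times y)\cdot\nabla\psi_k\,dV_{E_{k,j}}=0 .$$
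Let $g\to1_{\mathbb R\setminus I_k}$ boundedly and pointwise. Since $Z_k\subset\{x\cdot e\in I_k\}$, we obtain
$$\int(e\times\nu_k)\cdot\nabla_S\psi_k\,dW_{k,j}=\int_{\{x\cdot e\in I_k\}}(e\times\nu_k)\cdot\nabla_S\psi_k\,dW_{k,j}.$$
The right side tends to zero by (6.1) and (4.2). As $e$ is arbitrary, Lemma 4.1 gives (1.1) for $V_{E_j}$. ∎

### 6.2. Proof of Proposition 6.1

Let $\Sigma=\operatorname{spt}\sigma$, which is compact. Write $V=(\delta_n+\delta_{-n})\sigma$. The sign of $n$ will be chosen in Step 2.

*Step 1: no crossings.* We claim that there is a nondecreasing function $\omega$ with $\omega(0+)=0$ such that
$$\min_{|e|=1}\int_{B_r(x)}|n\times e|\,d\sigma\le\omega(r)r^2\qquad\text{for all }x\in\Sigma.\tag{6.2}$$
Rescale $V$ about points $x_k\in\Sigma$ by radii $r_k\to0$. A subsequence converges to a symmetric $V_\infty\in\mathcal A_\Lambda$ with quadratic area growth. Its shape operator is zero, because $\int_{B_{Rr_k}(x_k)}|A|^2dV\to0$ for each $R$. Its weight is integral by Allard's theorem. It suffices to show that $V_\infty$ consists of parallel planes.

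Disintegrate $V_\infty$ with respect to $y$. By (1.1) with $A=0$, almost every fibre measure is invariant under translations in $y^\perp$. Thus $V_\infty=\int V_\Pi\,d\lambda(\Pi)$ for a measure $\lambda$ on oriented affine planes. The area growth shows that $\lambda$ is finite.

The density of $\|V_\infty\|$ at $x$ is $\lambda\{\Pi'\ni x\}$. By Fubini's theorem, this equals $\lambda\{\Pi,-\Pi\}$ at a.e. point of a given plane $\Pi$, where $-\Pi$ has the opposite orientation. So $\lambda\{\Pi,-\Pi\}\ge1$ for $\lambda$-a.e. $\Pi$. Hence $V_\infty$ is a finite sum of planes $\Pi_\alpha$.

Suppose two of them meet in a line. Take a ball $B$ centred on the line that meets only planes containing the line. Choose a constant vector $N$ and normals $n_\alpha$ with $n_\alpha\cdot N>\frac12$ for all $\alpha$. Lemma 6.2 applies to $V_\infty$ with $N_i=N$.

Up to a constant, the resulting $f$ is a positive combination of indicators of the half-spaces with outer normals $n_\alpha$. Its top level set is their intersection, a wedge with angle strictly between $0$ and $\pi$. The first variation of its boundary has a singular part on the edge, contrary to (2.1). This proves (6.2).

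*Step 2: orientation.* Fix a smooth $\xi$ with $1_{B_2}\le\xi\le1_{B_3}$. For $\operatorname{dist}(x,\Sigma)<r$, average $n\otimes n$ against the measure $\xi((\cdot-x)/r)\sigma$. By (6.2) and the density bounds, the average lies within $C\omega(4r)$ of a rank-one projection. For small $r$, its top eigenline therefore depends smoothly on $(x,r)$, with $x$-derivative at most $C/r$.

Fix $x_0\in\Sigma$ and a small $r_0$. The set
$$\{(x,r):x\in B_{r_0}(x_0),\ \operatorname{dist}(x,\Sigma)<r\le r_0\}$$
deformation retracts onto $B_{r_0}(x_0)\times\{r_0\}$, so it is contractible. On it the eigenline lifts to a smooth unit vector $N_r(x)$.

For $\sigma$-a.e. $x$ the eigenline converges to $\mathbb Rn(x)$ as $r\to0$. By continuity in $r$, the vector $N_r(x)$ converges too. Choose the sign of $n$ so that $N_r\to n$ a.e.

*Step 3: the exceptional set.* Let $x\in\Sigma$ with $B_r(x)\subset B_{r_0}(x_0)$. Apply (6.2) on $B_{20r}(x)$, with minimizer $e$. On the connected set
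$$\big(B_r(x)\times\{r\}\big)\cup\big((\Sigma\cap B_r(x))\times[r/2,r]\big)$$
the eigenlines are within $C\omega(20r)$ of $\mathbb Re$. For small $r_0$ this gives
$$|N_s(z)-N_r(x)|\le\tfrac1{10}\qquad\text{for }z\in\Sigma\cap B_r(x),\ s\in[r/2,r],\tag{6.3}$$
$$\int_{B_{20r}(x)}|n\times N_r(x)|\,d\sigma\le C\omega(20r)r^2.\tag{6.4}$$

Let $Y_r=\Sigma\cap\{|n\cdot N_r|\le\frac12\}$ and $F(y)=\frac34-(y\cdot N_r(x))^2$. By (6.4), Lemma 5.1 applies to $F$ on $B_{20r}(x)$. By (6.3), $F(\pm n)\ge\frac13$ on $Y_r\cap B_r(x)$. Consequently
$$\sigma(Y_r\cap B_r(x))\le C\Big(\int_{B_{20r}(x)}|A|\,d\sigma\Big)^2\le Cr^2\int_{B_{20r}(x)}|A|^2d\sigma.\tag{6.5}$$

Let $B=B_{r_0/4}(x_0)$. A covering with bounded overlap gives $\sigma(Y_r\cap B')\le Cr^2$, so
$$\int_{Y_r\cap B'}|\nabla N_r|\,d\sigma\le Cr.$$
Multiply $N_r$ by a cutoff equal to $1$ near $\Sigma$, so that it is defined on a neighbourhood of $B'$. Since $N_r\to n$ a.e., Lemma 6.2 applies along a sequence $r\to0$. It yields $f\in BV(B;\mathbb Z)$ with $-Df=n\sigma$, whose superlevel sets $E_j$ have shape operators.

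Both $\sum_j|D1_{E_j}|(B)$ and $\sum_j\int|A_j|^2$ are finite. By (2.2), only finitely many of the boundaries meet $B_{r_0/8}(x_0)$. So $f$ is bounded on that ball.

*Step 4: density one.* Let $x\in\Sigma\cap B$ and let $r$ be small. By (6.5) and covering, the set $Y=B_r(x)\cap\bigcup_{i\ge0}Y_{2^{-i}r}$ satisfies
$$\sigma(Y)\le Cr^2\int_{B_{21r}(x)}|A|^2d\sigma=o(r^2).$$
For a.e. $z\in B_r(x)\setminus Y$, the numbers $n(z)\cdot N_{2^{-i}r}(z)$ have modulus greater than $\frac12$ and tend to $1$. By (6.3), consecutive ones differ by at most $\frac1{10}$. So all of them exceed $\frac12$, and therefore $n(z)\cdot N_r(x)>0$. With (6.4) we obtain
$$\int_{B_r(x)}|n-N_r(x)|\,d\sigma=o(r^2).$$
Now $|D1_{E_j}|\le\sigma$ and $\nu_{E_j}=n$. Applying (HS) to $(E_j-x)/r$ shows that $|D1_{E_j}|$ has density at most one at $x$. On its support the density is at least one. Thus each $E_j$ bounds a sheet. ∎

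## 7. Layered surfaces are strong limits of embedded surfaces

Let $\sigma$ be layered, with support $\Sigma$. For a height function $f$, write $-Df=n\sigma$. All its sheets have normal $n$. By Lemma 5.2(3), applied at density points of intersections, their shape operators agree a.e. where they overlap. Summing (1.1) over the sheets and their reflections shows that $(\delta_n+\delta_{-n})\sigma$ has a shape operator locally, and by uniqueness globally. Moreover, locally $Q(A)\sigma$ is the sum of the energy measures of the sheets.

We first smooth a single sheet by convolution and thresholding, as in one step of the Merriman–Bence–Osher scheme. Let $\rho_\delta$ be a standard radial mollifier, positive exactly on $B_\delta$.

**Lemma 7.1.** *Let $E$ bound a sheet $\Gamma$ in $\Omega$. On each compact subset of $\Omega$, $\frac12$ is a regular value of $\rho_\delta*1_E$ for small $\delta$. The level surface $\Gamma^\delta$ and its shape operator $A^\delta$ satisfy*
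$$\mathcal H^2\llcorner\Gamma^\delta\rightharpoonup\mathcal H^2\llcorner\Gamma,\qquad Q(A^\delta)\,\mathcal H^2\llcorner\Gamma^\delta\rightharpoonup Q(A)\,\mathcal H^2\llcorner\Gamma\qquad\text{in }\Omega .$$

*Proof.* Every point of $\Gamma^\delta$ is within $\delta$ of $\Gamma$. Rescale by $\delta$ about points of a compact part of $\Gamma$. By Lemma 5.2(2), the functions $\rho_\delta*1_E$ subconverge smoothly to the mollification of a half-space. The $\frac12$-level set of that function is the boundary plane, and it is regular. This proves the first claim. It also shows that the rescaled $\Gamma^\delta$ converge smoothly to the same plane as the rescaled $\Gamma$.

For $z$ near $\Gamma^\delta$ define
$$k_\delta(z,x)=\frac{\rho_\delta(z-x)}{\int_\Gamma\rho_\delta(z-x')\,d\mathcal H^2(x')},$$
$$X(z)=\int_\Gamma k_\delta(z,x)\,\nu(x)\,d\mathcal H^2(x),\qquad b(z)=\int_\Gamma k_\delta(z,x)\,x\,d\mathcal H^2(x).$$
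The unit normal of $\Gamma^\delta$ is $X/|X|$. For a plane, $b$ is the orthogonal projection onto it. The rescaling argument gives, locally uniformly for $z\in\Gamma^\delta$ and $x\in\Gamma$,
$$|X(z)|\to1,\qquad|\nabla_zk_\delta|\le C\delta^{-3},\qquad\int_{\Gamma^\delta}k_\delta(z,x)\,d\mathcal H^2(z)\to1.\tag{7.1}$$
Fubini's theorem now gives convergence of the area measures.

Let $x\in\Gamma$ and $z\in\Gamma^\delta\cap B_\delta(x)$. Since $\int_\Gamma\nabla_zk_\delta\,d\mathcal H^2=0$, we may subtract any constant from $\nu$ when computing $DX$. Lemma 5.2(1) then gives
$$|A^\delta(z)|^2\le C\delta^{-2}\int_{\Gamma\cap B_{40\delta}(x)}|A|^2d\mathcal H^2.\tag{7.2}$$
If $x$ satisfies Lemma 5.2(3), then uniformly for such $z$,
$$X(z)\to\nu(x),\qquad Db(z)\to P_{\nu(x)},\qquad DX(z)=A(x)Db(z)+o(1).$$
Since $A\nu=A^T\nu=0$, it follows that $A^\delta(z)\to A(x)$. In particular $A$ is symmetric.

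For $\zeta\in C_c(\Omega)$, write $\int_{\Gamma^\delta}\zeta Q(A^\delta)=\int_\Gamma q_\delta$, where
$$q_\delta(x)=\int_{\Gamma^\delta}k_\delta(z,x)\,\zeta(z)\,Q(A^\delta(z))\,d\mathcal H^2(z).$$
We have shown that $q_\delta\to\zeta Q(A)$ a.e., and that $|q_\delta|$ is bounded by a multiple of the right side of (7.2). By the upper density bound, the averaging operators in (7.2) are locally uniformly bounded on both $L^1$ and $L^\infty$. So the family $q_\delta$ is equi-integrable, and Vitali's theorem finishes the proof. ∎

To glue these smoothings we need uniqueness of the local stacks.

**Lemma 7.2.** *If $f,f'$ are height functions of $\sigma$ near $x$, then $f'=\pm f+j$ near $x$ for some integer $j$.*

*Proof.* We may assume $x\in\Sigma$. Let $n,n'$ be the corresponding normals. Take $z_k\in\Sigma$ near $x$ and $r_k\to0$. By Lemma 5.2(2), the superlevel sets of $f$ whose sheets meet $B_{r_k}(z_k)$ subconverge, after rescaling, to half-spaces. These are nested, so they have the same normal. Hence the mean oscillation of $n$ on $B_r(z)$ with respect to $\sigma$ tends to zero as $r\to0$, uniformly for $z\in\Sigma$ near $x$.

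The same holds for $n'$, and therefore for $s=n\cdot n'\in\{\pm1\}$. So the means of $s$ on all small balls centred on $\Sigma$ near $x$ are close to $\pm1$. By the density bounds, the sign is the same for two such balls that are nested and have radii in ratio $2$.

Fix a small $r$ and $z\in\Sigma\cap B_{r/2}(x)$. Follow the chain $B_r(x)\supset B_{r/2}(z)\supset B_{r/4}(z)\supset\cdots$. Lebesgue differentiation shows that $s$ is a.e. constant on $B_{r/2}(x)$. Thus $Df'=\pm Df$ there. ∎

**Proposition 7.3.** *In Theorem 4, (1) implies (3).*

*Proof.* Cover $\Sigma$ by finitely many open balls $\Omega_\alpha$, with height functions $f_\alpha$ defined near $\overline{\Omega}_\alpha$. For $\eta\ge0$ let $g_\eta(t)=\operatorname{sign}t+\eta t$. Define a set $\Sigma_{\delta,\eta}\subset\bigcup\Omega_\alpha$ by
$$\Sigma_{\delta,\eta}\cap\Omega_\alpha=\bigcup_{s\in\mathbb Z+1/2}\{x\in\Omega_\alpha:\ (\rho_\delta*g_\eta(f_\alpha-s))(x)=0\}.$$
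Since $g_\eta$ is odd, the right side is unchanged when $f_\alpha$ is replaced by $\pm f_\alpha+j$. By Lemma 7.2 and compactness, the definition is consistent for small $\delta$. Only finitely many $s$ contribute. The set is relatively closed in each $\Omega_\alpha$ and lies within distance $\delta$ of $\Sigma$, so it is compact.

For $\eta=0$ and $s=j-\frac12$, the defining function is $2\rho_\delta*1_{\{f_\alpha\ge j\}}-1$. By Lemma 7.1, zero is a regular value of it. Fix $\delta$. For small $\eta$, each zero set is then smooth, and it converges smoothly to the corresponding surface $\Gamma_j^\delta$ as $\eta\to0$.

For $\eta>0$ the defining function is strictly decreasing in $s$. So the zero sets are pairwise disjoint, and $\Sigma_{\delta,\eta}$ is a smooth closed embedded surface.

Let $\eta\to0$ and then $\delta\to0$. By Lemma 7.1 and a partition of unity, the area measures converge to $\sigma$ and the energy measures to $Q(A)\sigma$. All supports lie in a fixed compact set, so a diagonal sequence satisfies (3). ∎

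## 8. Proofs of Theorems 2, 3 and 4

**Lemma 8.1.** *If $\sigma\ne0$ is layered, then $\mathcal W(2\sigma)\ge20\pi/3$. Equality holds exactly when $\sigma$ is the area measure of a round sphere.*

*Proof.* Since $|A|^2\ge H^2/2$, we have $Q(A)\ge\frac5{24}H^2$. By (2.3), $\int H^2d\sigma\ge16\pi$. This proves the inequality, and round spheres attain it.

In the case of equality, (2.3) shows that every $x_0\in\operatorname{spt}\sigma$ has density one and satisfies
$$H(x)|x-x_0|^2=4(x-x_0)\cdot n(x)\qquad\text{for a.e. }x.$$
By Fubini's theorem there is an $x$ with $H(x)\ne0$ for which this holds for a.e. $x_0$. So $\operatorname{spt}\sigma$ lies in a sphere, of radius $R$ say. The same identity then gives $H^2=4/R^2$ a.e. Hence $\sigma(\mathbb R^3)=4\pi R^2$, and $\sigma$ is the area measure of the whole sphere. ∎

The next lemma excludes vanishing, in the sense of Lions' concentration-compactness method.

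**Lemma 8.2.** *For the sequence constructed in Section 4 there is $c>0$ such that, for every $R\ge0$,*
$$\liminf_k\sup_{|a|\ge R}\mu_k(B_2(a))\ge c\,(M-\mu(\mathbb R^3))^2.$$

*Proof.* Let $F\in C_c^\infty(B_2(a))$. For a regular value $t>0$ of $F|_{S_k}$, let $\ell(t)$ be the length of the level curve. Stokes' theorem gives $\int_{\{F>t\}}\nu_k\,d\mu_k=\frac12\oint x\times dx$, which has norm at most $\ell(t)^2$. Its norm is also at most $\mu_k(B_2(a))$. Take the geometric mean of these bounds, integrate in $t$, and do the same for $-F$. This gives
$$\Big|\int F\nu_k\,d\mu_k\Big|\le\mu_k(B_2(a))^{1/2}\int|\nabla_SF|\,d\mu_k .$$
Let $(\zeta_a)_{a\in\mathbb Z^3}$ be a partition of unity by translates of one smooth function, with $\zeta_a$ supported in $B_2(a)$. Apply the inequality to the components of $\zeta_a\theta_k$ and sum over $|a|\ge R$. By (4.2),
$$\mu_k(\mathbb R^3\setminus B_{R+2})\le C\sup_{|a|\ge R}\mu_k(B_2(a))^{1/2}+o(1).$$
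By (4.1), the left side has lower limit at least $M-\mu(\mathbb R^3)$. ∎

**Proof of Theorem 2.** *Lower bound.* Let $u_k\,dx\rightharpoonup\mu$. We may assume that the energies converge to a finite limit. By Section 4 and Proposition 6.1, $\mu/2$ is layered and $\mathcal W(\mu)\le\lim\mathcal G_{\varepsilon_k}(u_k,v_k)$.

Suppose $\mu(\mathbb R^3)<M$. By Lemma 8.2, along a subsequence there are points $a_k\to\infty$ such that the translates of $\mu_k$ by $-a_k$ converge to some $\mu'\ne0$. The same results apply to the translated sequence, so $\mu'/2$ is layered. Apply (4.4) on the balls $B_R$ and $B_R(a_k)$, which are disjoint for large $k$, and let $R\to\infty$. With Lemma 8.1 we get
$$\lim\mathcal G_{\varepsilon_k}(u_k,v_k)\ge\mathcal W(\mu)+\mathcal W(\mu')\ge\mathcal W(\mu)+\tfrac{20\pi}3 .$$

*Upper bound.* Let $\mathcal G_0(\mu)<\infty$. Take the surfaces $\Sigma_i$ given by Proposition 7.3 for $\sigma=\mu/2$. If $\mu(\mathbb R^3)=M$, dilate them by factors tending to $1$ so that their area is $M/2$. This does not change their energy. If $\mu(\mathbb R^3)<M$, add to $\Sigma_i$ a disjoint round sphere that makes the total area $M/2$, with centre tending to infinity.

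In both cases we obtain smooth closed embedded surfaces whose doubled area measures have mass $M$ and converge to $\mu$, with $\mathcal W\to\mathcal G_0(\mu)$. Section 4.5 and a diagonal argument give a recovery sequence. ∎

**Proof of Theorem 3.** A sphere in Section 4.5 gives $\limsup_{\varepsilon\to0}\inf\mathcal G_\varepsilon\le20\pi/3$.

By Lemma 8.2, every sequence of bounded energy has a subsequence whose suitable translates converge to some $\mu\ne0$. By Theorem 2 and Lemma 8.1, the lower limit of the energies is at least $\mathcal G_0(\mu)\ge20\pi/3$. Equality forces $\mu(\mathbb R^3)=M$, with $\mu/2$ the area measure of a round sphere. Since this applies to every subsequence, both assertions follow. ∎

**Proof of Theorem 4.** Proposition 7.3 gives (1)⇒(3), and (3)⇒(2) is trivial. Assume (2), with $\sigma\ne0$. Along a subsequence the areas converge to some $M/2>0$. After dilations tending to the identity, they all equal $M/2$. Section 4.5 and a diagonal argument give a sequence of bounded energy converging to $2\sigma$. By Theorem 2, $\sigma$ is layered. ∎

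**Remark.** Sections 5–8 use that $\int|A|^2$ is scale invariant for two-dimensional surfaces. For $d\ge4$, Theorem 1 identifies the Γ-limit at smooth embedded hypersurfaces, but we do not determine its full domain.
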